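\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\la{\lambda}
\newcommand\vt{\vartheta}
\newcommand\SL{\sqrt L}
\newcommand\cS{\mathcal S}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[The critical index of Bochner-Riesz means]{Resonances, rough metrics and the critical index of Bochner-Riesz means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical index of Bochner-Riesz summability for a generic metric of class $C^s$, $0\le s<2$, on a compact manifold, in every dimension $n\ge2$ and for every $1\le p\le\infty$. This index is positive for all $p\ne2$, and it is an upper bound for every $C^s$ metric. In particular, H\"ormander's multiplier theorem holds with its usual order for all $C^s$ metrics if and only if $s\ge1$. We also treat smooth metrics on $\RR^n$, $n\ge3$, which are Euclidean outside a compact set. For these, the index $n|1/p-1/2|$ given by heat kernel bounds can be improved if and only if no sequence of resonances approaches the real axis faster than every power.
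\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How smooth must a function $F$ be for $F(\SL)$ to act on $L^p$? For $L=-\Delta$ on $\RR^n$ and $1<p<\infty$, H\"ormander \cite{Ho} showed that it suffices to have
\begin{equation}\label{Hor}
\sup_{t>0}\|\eta\,F(t\,\cdot)\|_{W^{\beta,2}}<\infty
\end{equation}
with $\beta>n/2$, where $0\neq\eta\in C_c^\infty(0,\infty)$ is fixed. For a given $p$ and a general non-negative self-adjoint operator $L$, the standard test is provided by the Bochner-Riesz means $S_R^\delta(L)=(I-L/R^2)_+^\delta$ and their \emph{critical index}
$$
\delta_L(p)=\inf\Big\{\delta>0:\ \sup_{R>0}\|S_R^\delta(L)\|_{p\to p}<\infty\Big\}.
$$
Write $\vt=\vt(p)=|1/p-1/2|$. The Bochner-Riesz conjecture asserts that $\delta_{-\Delta}(p)=\max\{n\vt-1/2,0\}$. It holds for $n=2$ \cite{CS}, and a proof for $n=3$ is given in the recent preprint \cite{OA}. For $\vt\ge1/(n+1)$ it follows from the Stein-Tomas restriction theorem by an argument of Fefferman and Stein \cite{Fe}.

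That argument was carried over to smooth compact manifolds by Sogge \cite{So1}, and to nontrapping asymptotically conic manifolds by Guillarmou, Hassell and Sikora \cite{GHS}. Chen, Ouhabaz, Sikora and Yan \cite{COSY} turned it into a general principle: finite speed of propagation and a restriction estimate imply multiplier theorems and endpoint bounds, with no regularity required of the kernels. If only Gaussian heat kernel bounds are known, one obtains $\delta_L(p)\le n\vt$, see \cite{DOS,COSY}.

These are sufficient conditions. The restriction estimate is known to fail for metrics less regular than $C^2$ \cite{SS,KST1} and in the presence of trapping \cite{GHS}. It does not follow that summability deteriorates. The passage from $L^p\to L^2$ bounds to $L^p\to L^p$ bounds uses H\"older's inequality, which is wasteful already on $\RR^n$ when $\vt<1/(n+1)$. To our knowledge, the only lower bound available for these operators has been the Euclidean one, obtained by transplantation \cite{KeST}. In this paper we show that summability does deteriorate, and we compute by how much.

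Let $M$ be a compact connected smooth manifold without boundary, of dimension $n\ge2$. Let $L=-\Delta_g$, where the metric $g$ is of class $C^s$ and is comparable to a smooth metric. For $s=0$ this means bounded and measurable, and for $s=1$ it means Lipschitz. Let $\mathcal G^s$ be the Baire space of metrics which are $C^s$ limits of smooth ones. Thus $\mathcal G^0$ and $\mathcal G^1$ consist of the continuous and the continuously differentiable metrics. Put $\bar s=\min\{s,1\}$ and
\begin{equation}\label{ds}
\delta_s(p)=\max\Big\{n\vt-\frac{\bar s}2,\ \Big(\frac{2(n-1)}{2+s}+1-\bar s\Big)\vt\Big\}.
\end{equation}
For $s>0$ the two expressions agree at $q_s$ and at its conjugate $p_s$, where
$$
q_s=\frac{2(n+1+\kappa)}{n-1},\qquad \kappa=\min\Big\{s,\frac{2-s}{s}\Big\}.
$$

\medskip
\noindent{\bf Theorem A.} {\it Let $0\le s<2$.
\begin{itemize}
\item[(i)] For all $g$ in a residual subset of $\mathcal G^s$,
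$$\delta_L(p)=\delta_s(p)\qquad\text{for every } 1\le p\le\infty.$$
\item[(ii)] For every metric of class $C^s$ one has $\delta_L(p)\le\delta_s(p)$. If $1\le p<2$, with $p\ne p_s$ when $s>0$, then $S_R^{\delta_s(p)}(L)$ is of weak-type $(p,p)$ uniformly in $R$.
\end{itemize}}
\medskip

So for these metrics, unlike the Euclidean one, the method of Fefferman and Stein gives the exact answer for every $p$. For example, a generic continuous metric has index $n\vt$, and a generic $C^1$ metric has index $\max\{n\vt-\frac12,\frac23(n-1)\vt\}$. We obtain the optimal multiplier theorem as well.

\medskip
\noindent{\bf Theorem B.} {\it Let $0\le s<2$, $1<p<\infty$ and $p\ne2$. If $g$ is of class $C^s$ and a bounded Borel function $F$ satisfies \eqref{Hor} with $\beta>\delta_s(p)+1/2$, then $F(\SL)$ is bounded on $L^p(M)$. For the metrics of Theorem A (i), this statement is false for every $\beta<\delta_s(p)+1/2$.}
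\medskip

The order needed to cover all $1<p<\infty$ is therefore $(n+1-\bar s)/2$.

On a non-compact manifold the same phenomenon occurs for smooth metrics. Let $g$ be a smooth metric on $\RR^n$ which is Euclidean outside a compact set. The \emph{resonances} of $L$ are the poles of the continuation of $(L-\zeta^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ from $\Im\zeta>0$ across the positive real axis, see \cite{DZ}.

\medskip
\noindent{\bf Theorem C.} {\it Let $n\ge3$ and let $g$ be as above. Exactly one of the following holds.
\begin{itemize}
\item[(i)] There are resonances $\zeta_j$ with $\Re\zeta_j\to\infty$ and $\Im\zeta_j=O(|\zeta_j|^{-N})$ for every $N$. In this case $\delta_L(p)=n\vt$ for all $1\le p\le\infty$.
\item[(ii)] There is $a\ge0$ such that for all $\chi\in C_c^\infty(\RR^n)$
\begin{equation}\label{poly}
\|\chi(L-(\la+i0)^2)^{-1}\chi\|_{2\to2}\le C_\chi\la^{a-1},\qquad\la\ge1.
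\end{equation}
In this case, for all $1\le p\le\infty$,
$$\delta_L(p)\le n\vt-\frac{\min\{1,(n+1)\vt\}}{2(1+a)}.$$
\end{itemize}}
\medskip

Both cases occur. In particular the nontrapping hypothesis in the multiplier theorems of \cite{GHS} and \cite[Corollary 9.2]{COSY} cannot be removed.

The lower bounds are the main contribution, and they have a common source. A concentrated eigenfunction gives no obstruction by itself, since the projection onto it may have a small norm on $L^p$. One needs a concentrated state which \emph{leaks}, and which during its lifetime fills all the volume allowed by the speed of propagation. H\"older's inequality is then sharp. For Theorem C we use resonant states, observed from far away as in Tao's proof that the Bochner-Riesz conjecture implies the restriction conjecture \cite{T2}. For Theorem A we construct such states by small conformal changes of the metric. We start from the waveguides of Smith and Sogge \cite{SS} and from localisation by oscillating coefficients \cite{NW,CZ,KST1}. The new steps are to open the waveguide to almost unit width and to tune the rate of leakage.

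Part 1 contains the lower bounds and is independent of the rest. Part 2 contains the matching upper bounds, and Part 3 gives examples. We do not decide the weak-type estimate at $p=p_s$, nor the exact index in Theorem C (ii) in general.

\part{Resonances imply lower bounds}

\section{Bochner-Riesz means and the resolvent}

We write $d=n-1$, and $B_r$ for the Euclidean ball of radius $r$ centred at $0$. All our operators are defined by their quadratic forms. They have finite speed of propagation, and
\begin{equation}\label{heat}
\|e^{-tL}\|_{p\to q}\lesssim t^{-\frac n2(\frac1p-\frac1q)},\qquad 1\le p\le q\le\infty,
\end{equation}
for $0<t\le1$ on $M$ and for all $t>0$ on $\RR^n$, see \cite{Da} and \cite[Section 2]{COSY}. By duality and interpolation, $\delta_L(p)$ is a non-decreasing function of $\vt(p)$. Uniform boundedness for one order $\delta$ implies it for all larger orders.

\begin{lemma}\label{res}
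Let $2<q<\infty$, $\delta>0$ and $\sup_R\|S_R^\delta(L)\|_{q\to q}\le K$. If $0<|\Im z|\le\Re z$ and $2\le r\le q$, then
$$
\|(L-z)^{-1}\|_{r\to r}\le\frac{C_{\delta,K}}{|\Im z|}\Big(\frac{\Re z}{|\Im z|}\Big)^{\delta\vt(r)/\vt(q)}.
$$
\end{lemma}

\begin{proof}
For non-real $w$ we have $(\delta+1)\int_0^\infty y^\delta(y+w)^{-\delta-2}dy=w^{-1}$. Hence
$$
(L-z)^{-1}=(\delta+1)\int_0^\infty y^\delta(y-z)^{-\delta-2}S^\delta_{\sqrt y}(L)\,dy.
$$
Taking norms gives the case $r=q$. The case $r=2$ is the spectral theorem, and the rest follows by interpolation.
\end{proof}

\section{Lower bounds - H\"older metrics}\label{sec3}

\noindent{\bf 3.1. Statement.} The lower bound in Theorem A comes from the following perturbation result.

\begin{theorem}\label{pert}
Let $g$ be a smooth metric on $M$ which is flat on some open set. Let $0\le s<2$, $2<q<\infty$ and $0<\delta<\delta_s(q)$. Then there are smooth metrics $g_\la$, conformal to $g$, such that as $\la\to\infty$
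$$
g_\la\to g\ \text{ in } C^s\qquad\text{and}\qquad\sup_R\|S_R^\delta(-\Delta_{g_\la})\|_{q\to q}\to\infty.
$$
\end{theorem}

\begin{proof}[Proof of the lower bound in Theorem A (i)]
For rational $q>2$, rational $\delta\in(0,\delta_s(q))$ and $K\in\mathbb N$, let $\mathcal A$ be the set of $g\in\mathcal G^s$ with $\sup_R\|S_R^\delta(-\Delta_g)\|_{q\to q}\le K$.

If $g_j\to g$ uniformly, then $(I-\Delta_{g_j})^{-1}\to(I-\Delta_g)^{-1}$ in norm on $L^2$ by the Lax-Milgram lemma. By polynomial approximation each $S^\delta_R$ converges in norm on $L^2$. Fatou's lemma now shows that $\mathcal A$ is closed.

A smooth metric equals $I+O(|x|^2)$ in normal coordinates. It can therefore be made flat on a ball of radius $r$ by a change of size $O(r^{2-s})$ in $C^s$. So Theorem \ref{pert} applies to a dense set of metrics, and $\mathcal A$ has empty interior.

Outside the countable union of the sets $\mathcal A$ we have $\delta_L(q)\ge\delta_s(q)$ for all rational $q>2$. This extends to all exponents, since $\delta_L$ is monotone and $\delta_s$ is continuous in $\vt$.
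\end{proof}

\noindent{\bf 3.2. Three lemmas.} Fix $\sigma\in(s,1)$ if $s<1$, and $\sigma\in(s,2)$ if $s\ge1$. Let $\la$ be large and put
$$
\bar\sigma=\min\{\sigma,1\},\qquad\rho=\la^{\bar\sigma-1},\qquad z=\la^2+2i\la.
$$
In this section $X\lessapprox Y$ means $X\le C(\log\la)^CY$. The first lemma converts a refractive index $1+b$ into a conformal factor.

\begin{lemma}\label{conf}
Let $b\in C^\infty(\RR^n)$ be real, with $\|b\|_{C^s}$ small. There is a real $\psi\in C^\infty(\RR^n)$ with $\|\psi\|_{C^s}\lesssim\|b\|_{C^s}$, radial if $b$ is radial, such that for $\tilde g=e^\psi dx^2$ and $\alpha=(n-2)/4$
$$
(\Delta_{\tilde g}+z)(e^{-\alpha\psi}u)=e^{-(1+\alpha)\psi}Pu,\qquad P=\Delta+\la^2(1+b)+2i\la e^\psi.
$$
The constants do not depend on $\la$.
\end{lemma}

\begin{proof}
We have $\Delta_{\tilde g}(e^{-\alpha\psi}u)=e^{-(1+\alpha)\psi}(\Delta-\alpha\Delta\psi-\alpha^2|\nabla\psi|^2)u$. So we must solve
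$$
e^\psi-\la^{-2}(\alpha\Delta\psi+\alpha^2|\nabla\psi|^2)=1+b.
$$
If $n=2$, take $\psi=\log(1+b)$. Otherwise put $G=(I-\alpha\la^{-2}\Delta)^{-1}$ and write the equation as
$$
\psi=G\big(b-(e^\psi-1-\psi)+\alpha^2\la^{-2}|\nabla\psi|^2\big).
$$
The kernels of $G$ and $\la^{-1}\nabla G$ have $L^1$ norms independent of $\la$, and $C^s$ is a Banach algebra. Hence the right side is a contraction on a small ball for the norm $\|\psi\|_{C^s}+\la^{-1}\|\nabla\psi\|_{C^s}$. If $b$ is radial, it preserves radial functions. The fixed point is smooth by elliptic regularity.
\end{proof}

The second lemma builds a cavity of radius $\rho$ whose lifetime is of order one. Let $j$ be the smooth radial solution of $\Delta j+j=0$ on $\RR^k$ with $j(0)=1$. We shall use $k=n$ and $k=1$, where $j=\cos$.

\begin{lemma}\label{cav}
There is a smooth real radial function $b$ on $\RR^k$, supported in $\rho\le r\le2\rho$, with $\|b\|_{C^s}\lessapprox\la^{s-\sigma}$ and the following property. If $V$ is smooth and radial and $|V|\le3$, then the radial solution of
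$$
\Delta U+(\la^2(1+b)+\la V)U=0,\qquad U(0)=1,
$$
satisfies $|U|\lesssim1$ for $r\le10$, $|U(r)-j(\la r)|\lesssim r$ for $r\le\rho$, and
$$
|U|+\la^{-1}|U'|\lesssim\rho^{1/2}(\la r)^{-(k-1)/2}\qquad\text{for }2\rho\le r\le10.
$$
\end{lemma}

\begin{proof}
The function $y=(\la r)^{(k-1)/2}j(\la r)$ solves $y''+(\la^2-c_kr^{-2})y=0$, where $c_k=(k-1)(k-3)/4$. Let $\tilde y$ be the Bessel solution of the second kind, normalised by $y\tilde y'-y'\tilde y=\la$. With $\omega=\min\{1,(\la r)^{(k-1)/2}\}$ we have $|y|\lesssim\omega$ and $|\tilde y|\lesssim1/\omega$. For $\la r\ge1$ we also have $|y'|+|\tilde y'|\lesssim\la$ and $y=c\cos(\la r-c')+O(1/\la r)$ with $c\neq0$.

Fix a non-zero $v_0\ge0$ in $C_c^\infty(1,2)$. Put
$$
v(r)=K\rho^{-1}v_0(r/\rho),\qquad B(r)=\int_0^rvy^2,
$$
where $K\ge0$ is chosen so that $e^{-2B(2\rho)}=\rho$. The asymptotics of $y$ and an integration by parts show that $K\lesssim\log\la$ and $B(r)=\frac{c^2}2\int_0^rv+O(1)$. Consequently
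\begin{equation}\label{intv}
\int_0^rve^{2B}\lesssim e^{2B(r)}.
\end{equation}
Define
$$
\la^2b=4vyy'+v'y^2-v^2y^4.
$$
If $\sigma>1$, then $\rho=1$ and $b=0$. If $\sigma<1$, then $|b|+\la^{-1}|b'|\lessapprox(\la\rho)^{-1}=\la^{-\sigma}$. This gives the $C^s$ bound.

Differentiation shows that
$$
Y_0=e^{-B}y,\qquad Y_1=e^B\tilde y-2Y_0\int_0^rvy\tilde ye^{2B}
$$
solve $Y''+(\la^2(1+b)-c_kr^{-2})Y=0$ and have Wronskian $\la$. For $Y_1$ it is enough to note that $(Y_1/Y_0)'=\la Y_0^{-2}$. Put $m=\omega e^{-B}$. By \eqref{intv}, $|Y_0|\lesssim m$ and $|Y_1|\lesssim1/m$. For $r\ge\rho$ the same bounds hold for $Y_0'/\la$ and $Y_1'/\la$.

The function $Y=(\la r)^{(k-1)/2}U$ satisfies
\begin{equation}\label{volt}
Y(r)=Y_0(r)-\int_0^r\big(Y_1(r)Y_0(t)-Y_0(r)Y_1(t)\big)V(t)Y(t)\,dt.
\end{equation}
For $t\le r$ the ratio $m(t)^2/m(r)^2$ is at most $1/\rho$, and it is at most $1$ if $t\ge2\rho$. Therefore
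$$
\frac{|Y(r)|}{m(r)}\lesssim1+\int_0^r\big(1+\rho^{-1}1_{[0,2\rho]}(t)\big)\frac{|Y(t)|}{m(t)}\,dt.
$$
Gronwall's inequality gives $|Y|\lesssim m$ on $[0,10]$. Differentiating \eqref{volt} gives $|Y'|\lesssim\la m$ on $[\rho,10]$. For $r\le\rho$, \eqref{volt} gives $|Y-y|\lesssim r\omega$. Since $m=\rho^{1/2}$ for $r\ge2\rho$, the lemma follows.
\end{proof}

The third lemma places a one-dimensional cavity in a thin waveguide and then opens the guide. Fix $0<\epsilon<1/2$ and put
$$w_0=\la^{-2/(2+\sigma)},\qquad w_1=\la^{-\epsilon}.$$

\begin{lemma}\label{horn}
There are $c>0$, a smooth real $b$ on $\RR^n$ with $\|b\|_{C^s}\lesssim\la^{-c}$, and $u\in C_c^\infty(B_{10})$, such that for every $2\le r<\infty$
\begin{align*}
\|u\|_r&\approx\rho^{1/2}(\rho w_0^d)^{-\vt(r)},\\
\|(\Delta+z+\la^2b)u\|_r&\lesssim\la^{1-c}\|u\|_r+\la\rho^{1/2}w_1^{-d\vt(r)}.
\end{align*}
\end{lemma}

\begin{proof}
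We use coordinates $(t,x)\in\RR\times\RR^d$.

\emph{The guide.} Let $\nu=(2-\sigma)/4$. Choose a smooth even function $T(t)$ with values in $[w_0^\nu,w_1^\nu]$ such that $T=w_0^\nu$ for $|t|\le3\rho$, $T=w_1^\nu$ for $|t|\ge4$, and $|T^{(l)}|\lesssim T^{1-l}$ for all $l$. It is obtained by rounding the corners of a piecewise linear function with slopes $0,\pm1$. Put $w=T^{1/\nu}$ and $h=w'/w$. Then $|h^{(l)}|\lesssim T^{-1-l}$ and
\begin{equation}\label{scales}
T\ge w^{1/2},\qquad w^2T^{-2}\le w^\sigma,\qquad(\la w)^{-2}\le w^\sigma.
\end{equation}
Define
$$
A=w^{-d/2}e^{-|x|^2/2w^2},\qquad\phi=\tfrac12h|x|^2,\qquad b_0=2\phi_t+\phi_t^2+|\nabla_x\phi|^2-\frac{\Delta_xA}{\la^2A}.
$$
The transport equation $2A_t+2\nabla_x\phi\cdot\nabla_xA+A\Delta_x\phi=0$ holds exactly.

The function $b_0$ is a polynomial in $x/w$, with coefficients $O(w^\sigma)$ by \eqref{scales}. Let $b_2=\chi(x/(w\log\la))b_0$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. Then $|\partial^\gamma b_2|\lessapprox w^{\sigma-|\gamma|}$ for every multi-index $\gamma$. Since $|w'|\lesssim1$, this implies $\|b_2\|_{C^s}\lessapprox w_1^{\sigma-s}$. Indeed, use the mean value theorem for two points whose distance is small compared with $w$, and bound the two values separately otherwise. When $s>1$, do this for $\nabla b_2$.

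\emph{The wave.} Let $b_1(t)$ and $U(t)$ be given by Lemma \ref{cav} with $k=1$ and $V=2i$. Put $b=b_1+b_2$. For $t\ge2\rho$ we have $U=U_++U_-$, where $U_\pm=c_\pm e^{\pm i\zeta t}$, $\zeta=\sqrt z=\la+O(1)$ and $|c_\pm|\lesssim\rho^{1/2}$. Let $u_0$ be even in $t$, with
$$
u_0=UA\quad(|t|\le3\rho),\qquad u_0=\sum_\pm U_\pm Ae^{\pm i\la\phi}\quad(t\ge2\rho).
$$
The two definitions agree on the overlap, where $\phi=0$.

For $|t|\le3\rho$ the variables separate, and $(\Delta+z+\la^2b_1+\la^2b_0)u_0=0$. For $t\ge2\rho$ we have $b_1=0$. There the definition of $b_0$ and the transport equation give
\begin{multline*}
(\Delta+z+\la^2b_0)(U_\pm Ae^{\pm i\la\phi})\\
=U_\pm e^{\pm i\la\phi}\big[A_{tt}\pm i\la(2\phi_tA_t+\phi_{tt}A)+2(\zeta-\la)(\pm iA_t-\la\phi_tA)\big].
\end{multline*}
The bracket is at most $C(T^{-2}+\la w^2T^{-3})(1+|x|/w)^4A$. By \eqref{scales}, $T^{-2}\le w^{-1}\le\la w^{\sigma/2}$ and $w^2T^{-3}\le w^{1/2}$. Replacing $b_0$ by $b_2$ affects only the region $|x|\ge w\log\la$, where $e^{-|x|^2/8w^2}$ is smaller than any power of $\la$. Hence, for $|t|\le6$,
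$$
|u_0|+\la^{-1}w_1^{-\sigma/4}|(\Delta+z+\la^2b)u_0|\lesssim\big(1_{|t|\le2\rho}+\rho^{1/2}\big)w^{-d/2}e^{-|x|^2/4w^2}.
$$
The $L^r$ norm of the right side over $|t|\le6$ is $O(\rho^{1/r}w_0^{-d\vt(r)})$. The matching lower bound for $u_0$ follows from $U(t)=\cos\la t+O(|t|)$ on $|t|\le\rho$.

Finally put $u=\chi_1(t)\chi(x)u_0$, where $\chi_1\in C_c^\infty(-6,6)$ equals $1$ on $[-5,5]$. Derivatives of $\chi$ give errors smaller than any power of $\la$. Derivatives of $\chi_1$ are supported where $w=w_1$, and contribute $O(\la\rho^{1/2}w_1^{-d\vt(r)})$.
\end{proof}

\noindent{\bf 3.3. Proof of Theorem \ref{pert}.}
Multiplying $g$ by a constant only rescales $R$. So we may assume that the flat set contains an isometric copy of $B_{20}$. Given $b$, take $\psi$ from Lemma \ref{conf} and put $g_\la=e^{\chi\psi}g$, where $\chi\in C_c^\infty(B_{20})$ equals $1$ on $B_{10}$. For both choices of $b$ below, $g_\la\to g$ in $C^s$.

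Suppose that the means stay bounded along a sequence $\la\to\infty$. Lemmas \ref{res} and \ref{conf} then give
\begin{equation}\label{apriori}
\|u\|_r\lesssim\la^{\delta\vt(r)/\vt(q)-1}\|Pu\|_r,\qquad u\in C_c^\infty(B_{10}),\quad2\le r\le q.
\end{equation}

\emph{Case (1): $\delta$ is less than the first expression in \eqref{ds}.} Take $b$ and $U$ from Lemma \ref{cav}, with $k=n$ and $V=2ie^\psi$. Note that $b$ does not depend on $V$. Then $PU=0$. Let $u=\chi_1(|x|)U$. We have $\|u\|_q\gtrsim\la^{-n/q}$ and $|Pu|\lesssim\la\rho^{1/2}\la^{-(n-1)/2}$. So \eqref{apriori} with $r=q$ forces $\delta\ge n\vt(q)-\bar\sigma/2$. This is false if $\sigma$ was chosen close to $s$.

\emph{Case (2): $\delta$ is less than the second expression in \eqref{ds}.} Take $b$ and $u$ from Lemma \ref{horn}. Since $\|\psi\|_\infty\lesssim\la^{-c}$, the last estimate of that lemma also holds for $Pu$. Choose $r>2$ so close to $2$ that $\delta\vt(r)/\vt(q)<c$. The term $\la^{1-c}\|u\|_r$ can then be absorbed in \eqref{apriori}, and we obtain
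$$
\big(w_1^d/\rho w_0^d\big)^{\vt(r)}\lesssim\la^{\delta\vt(r)/\vt(q)}.
$$
Thus $\delta\ge\big(\frac{2d}{2+\sigma}+1-\bar\sigma-\epsilon d\big)\vt(q)$. This is false if $\sigma-s$ and $\epsilon$ were chosen small. \qed

\section{Lower bounds - trapping metrics}

We may scale so that $g$ is Euclidean outside $B_1$.

\begin{theorem}\label{trap}
If $L$ has resonances as in Theorem C (i), then $\delta_L(p)\ge n\vt(p)$ for all $p$.
\end{theorem}

\begin{proof}
There are no resonances on the positive real axis. So we can write $\zeta_j=\zeta=\la-i/\tau$, where $\tau\to\infty$ and $\la=\tau^{o(1)}$. There is a smooth outgoing solution $u\ne0$ of $(L-\zeta^2)u=0$. Outgoing means that, for $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$,
$$
(1-\chi)u=R_0(\zeta)f,\qquad f=[\Delta,\chi]u,
$$
where $R_0(\zeta)$ is the continued free resolvent. In particular $u$ does not vanish identically on $B_4$. Normalise it by $\|u\|_{L^2(B_4)}=1$. Then $\|f\|_2\lesssim\la$.

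For $|x-y|\ge1$, the kernel of $R_0(\zeta)$ is
$$c_n\zeta^{(n-3)/2}e^{i\zeta|x-y|}|x-y|^{-d/2}\big(1+O(|x-y|^{-1})\big),$$
and this expansion can be differentiated. Let $x=r\omega$ with $|\omega|=1$ and $4\le r\le2\tau$. Then $|e^{i\zeta r}|\approx1$, and $|x-y|=r-\omega\cdot y+O(1/r)$ for $y\in B_3$. It follows that both $u$ and $(i\zeta)^{-1}\partial_ru$ have the form
\begin{equation}\label{far}
r^{-d/2}e^{i\zeta r}\big(\Phi(\omega)+O(\tau^{o(1)}r^{-1})\big),\qquad\Phi(\omega)=c_n\zeta^{(n-3)/2}\hat f(\zeta\omega).
\end{equation}
Every $C^k$ norm of $\Phi$ on the sphere is at most $\tau^{o(1)}$.

Green's formula gives
$$
\Im\int_{|x|=r}\bar u\,\partial_ru=\frac{2\la}\tau\int_{B_r}|u|^2\,dV_g.
$$
Taking $r=\tau^{1/2}$ and inserting \eqref{far} on both sides, we find
$$
\|\Phi\|_2^2\le\tau^{-1+o(1)}\big(1+\tau^{1/2}\|\Phi\|_2^2\big).
$$
Hence $\|\Phi\|_2\le\tau^{-1/2+o(1)}$. Interpolation with the $C^k$ bounds, for $k$ arbitrarily large, gives $\|\Phi\|_\infty\le\tau^{-1/2+o(1)}$. By \eqref{far},
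$$|u|+|\partial_ru|\le\tau^{-n/2+o(1)}\qquad\text{for }\tau\le r\le2\tau.$$

Let $v$ be $u$ multiplied by a radial cut-off, at scale $\tau$, which equals $1$ on $B_\tau$ and is supported in $B_{2\tau}$. For $2<q<\infty$ we have
$$\|v\|_q\gtrsim1,\qquad\|(L-\zeta^2)v\|_q\le\tau^{-1-n\vt(q)+o(1)}.$$
Suppose the means of order $\delta$ are uniformly bounded on $L^q$. Since $v$ has compact support and $\zeta^2$ is not real, Lemma \ref{res} applies with $z=\zeta^2$. It gives $1\le\tau^{\delta-n\vt(q)+o(1)}$, so $\delta\ge n\vt(q)$. The other exponents follow by monotonicity.
\end{proof}

\part{Restriction estimates and upper bounds}

\section{Restriction with a loss implies multiplier theorems}

Let $E$ be the spectral resolution of $\SL$. For $1\le p<2$ and $\gamma>0$ consider the condition
$$
\|E[\la,\la+\mu)\|_{p\to2}\le C\mu^{n\vt}(1+\la/\mu)^\gamma\leqno{(R_{p,\gamma})}
$$
for all $\la\ge0$, and for all $\mu\ge1$ on $M$ or all $\mu>0$ on $\RR^n$. By \eqref{heat} it always holds with $\gamma=n\vt$, and only the case $\mu\le\la$ needs to be checked. The next result is an adaptation of \cite{COSY}.

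\begin{proposition}\label{mult}
Assume $(R_{p,\gamma})$.
\begin{itemize}
\item[(i)] If $F$ is even and supported in $[-1,1]$, and $\beta>\gamma+1/2$, then $\sup_{t>0}\|F(t\SL)\|_{p\to p}\lesssim\|F\|_{W^{\beta,2}}$. In particular $\delta_L(p)\le\gamma$.
\item[(ii)] $S_R^\gamma(L)$ is of weak-type $(p,p)$ uniformly in $R$.
\end{itemize}
\end{proposition}

\begin{proof}
Balls of radius $r$ have volume comparable to $V(r)$, where $V(r)=\min\{r,1\}^n$ on $M$ and $V(r)=r^n$ on $\RR^n$. By orthogonality, for all $r>0$ and all bounded Borel functions $G$,
\begin{equation}\label{basic}
V(r)^{2\vt}\|G(\SL)\|_{p\to2}^2\lesssim\sum_{l\ge0}(1+l)^{2\gamma}\sup_{l\le rx<l+1}|G(x)|^2.
\end{equation}
When $r>1$ on $M$, one first enlarges each spectral interval to length one.

Suppose that $G$ is even and $\hat G$ is supported in $[-r,r]$. Then the kernel of $G(\SL)$ is supported within distance $O(r)$ of the diagonal. Hence $\|G(\SL)\|_{p\to p}\lesssim V(r)^\vt\|G(\SL)\|_{p\to2}$, by \cite[Lemma 3.8]{COSY}. Also, the right side of \eqref{basic} is at most $Cr\int(1+r|x|)^{2\gamma}|G|^2dx$, because $G$ is reproduced by convolution with a Schwartz function of scale $1/r$.

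Let $F=\sum_{k\ge0}F_k$ be a Littlewood-Paley decomposition, with $\hat F_k$ supported in $[-2^k,2^k]$. Outside $[-2,2]$ we have $|F_k(x)|\le C_N(2^k|x|)^{-N}\|F\|_2$. Taking $G=F_k(t\,\cdot)$ and $r=2^kt$ gives
$$\|F_k(t\SL)\|_{p\to p}\lesssim2^{k(\gamma+1/2-\beta)}\|F\|_{W^{\beta,2}}.$$
This proves (i), since $(1-x^2)_+^\delta\in W^{\beta,2}$ for $\beta<\delta+1/2$.

For (ii) we use the Calder\'on-Zygmund argument of \cite{T1}, in the form given in the proof of \cite[Theorem 5.1]{COSY}. It rests on the decompositions of $(1-x^2/R^2)_+^\gamma$ in \cite[Lemmas 5.3 and 5.4]{COSY}, which are valid for any $\gamma>0$. They involve functions $n_k$ satisfying, with $N$ as large as we wish,
$$
|n_k(x)|\lesssim\begin{cases}(1+2^k|x|/R)^{-N},&k\le0,\\ 2^{-\gamma k}\big(1+2^k\big|1-|x|/R\big|\big)^{-N},&k>0.\end{cases}
$$
The restriction hypothesis enters that proof only through the estimate $V(2^k/R)^\vt\|n_k(\SL)\|_{p\to2}\lesssim1$. This estimate follows from \eqref{basic} with $r=2^k/R$.
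\end{proof}

\section{Restriction estimates - H\"older metrics}

\begin{proposition}\label{restr}
Let $g$ be of class $C^s$ on $M$, $0<s<2$. If $1\le p<2$ and $p\ne p_s$, then $(R_{p,\gamma})$ holds with $\gamma=\delta_s(p)$.
\end{proposition}

\begin{proof}[Proof of Theorems A and B]
By interpolation, $(R_{p_s,\gamma})$ holds for every $\gamma>\delta_s(p_s)$. For $s=0$ we use $\gamma=n\vt=\delta_0(p)$. Theorem A (ii) now follows from Proposition \ref{mult}. Together with Section \ref{sec3} it gives Theorem A (i).

For Theorem B we may assume $p<2$. Choose $p_0\in(1,p)$ with $\beta>\delta_s(p_0)+1/2$. Then $\beta>\max\{n\vt(p_0),1/2\}$. For such $\beta$, \cite[Theorem 4.4]{COSY} shows that finite speed of propagation, \eqref{heat} and the estimate of Proposition \ref{mult} (i) on $L^{p_0}$ make \eqref{Hor} sufficient for boundedness on $L^r$, $p_0<r<p_0'$. Conversely, suppose that \eqref{Hor} is sufficient on $L^p$ for some $\beta>1/2$. By the closed graph theorem the means of any order $\delta>\beta-1/2$ are uniformly bounded on $L^p$. So $\beta\ge\delta_L(p)+1/2$.
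\end{proof}

Put $q_*=2(n+1)/(n-1)$. For $\mu=1$, Proposition \ref{restr} is proved in \cite{Sm,KST1} when $p'\le q_*$ or $p=1$. For Lipschitz metrics it is proved in \cite{KST3} when $p'>(6n-2)/(n-1)$, and for all $p$ up to logarithms when $n=2$. We need all exponents and all widths, so we include a proof. Smoothing the coefficients on short slabs is the method of \cite{Ta,Sm}, and \cite{KST2,KST3} adapt the slabs to the concentration of the solution. We control the propagation by commutators, in the spirit of \cite{Kl}.

For $0<\theta\le1$ let $\cS_\theta$ be the class of symbols $f(t,x,\xi)$ on $\RR\times\RR^d\times\RR^d$, smooth in all variables, with $|\partial_x^\alpha\partial_\xi^\beta f|\le C_{\alpha\beta}\theta^{|\alpha|}$. Their Weyl quantisations $f^w$ are uniformly bounded on $L^2(\RR^d)$ by the Calder\'on-Vaillancourt theorem. For the calculus we refer to \cite[Chapter 4]{Z}.

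\begin{lemma}\label{disp}
Let $a\in\cS_\theta$ be real, with $\partial_\xi^2a\le-cI$ for $|\xi|\le1/2$, where $c>0$. Suppose that for some $\ell\ge1$
\begin{equation}\label{struct}
\nabla_xa=a'+a'',\quad a'\in\ell^{-1}\cS_\theta,\quad\nabla_xa'\in\ell^{-2}\cS_\theta,\quad a''\in\theta\ell^{-1}\cS_\theta.
\end{equation}
Let $U(t,t')$ be the unitary propagator of $D_t+a^w$, and let $\chi\in C_c^\infty(B_{1/4})$. There is $\epsilon_1>0$, independent of $\theta$ and $\ell$, such that
$$
\|\chi(D)U(t,t')\chi(D)\|_{1\to\infty}\lesssim|t-t'|^{-d/2}+\theta^d,\qquad|t-t'|\le\epsilon_1\ell.
$$
\end{lemma}

\begin{proof}
We estimate $U(\tau,0)$ for $1\le\tau\le\epsilon_1\ell$. Shorter times are covered by Bernstein's inequality, and negative times are symmetric. Put $\varphi=\max\{\theta,\tau^{-1/2}\}$. Then \eqref{struct} also holds with $(\varphi,\tau)$ in place of $(\theta,\ell)$.

Fix $y\in\RR^d$. Use a smooth partition of unity in frequency to write $\chi(D)\delta_y=\sum_\nu f_\nu$, where $\hat f_\nu$ is supported within $2\varphi$ of $\xi_\nu\in B_{1/4}$ and the points $\xi_\nu$ are $\varphi$-separated. Let $(x_\nu(t),\xi_\nu(t))$ be the Hamilton trajectory of $a$ starting at $(y,\xi_\nu)$. Let $Z_1,\dots,Z_{2d}$ be the quantisations of the components $z_k$ of
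$$
\Big(\frac{x-x_\nu(t)}{\varphi\tau},\ \frac{\xi-\xi_\nu(t)}{\varphi}\Big).
$$
These symbols are affine, so the commutators $[\partial_t+ia^w,Z_k]$ have exactly the symbols
$$
\frac{a_\xi(t,x,\xi)-a_\xi(t,x_\nu(t),\xi_\nu(t))}{\varphi\tau},\qquad-\frac{a_x(t,x,\xi)-a_x(t,x_\nu(t),\xi_\nu(t))}{\varphi}.
$$
Apply Taylor's formula to $a_\xi$ and $a'$, and estimate $a''$ directly. Each of these symbols then has the form $\tau^{-1}(e_0+\sum_le_lz_l)$ with $e_l\in\cS_\varphi$. Poisson brackets with the $z_l$ preserve $\cS_\varphi$, since $\varphi\tau\ge1$. Hence the commutator of $\partial_t+ia^w$ with a product $Z^I$ of $|I|$ such operators is a sum of terms $\tau^{-1}e^wZ^J$ with $e\in\cS_\varphi$ and $|J|\le|I|$. By Gronwall's inequality, for every $K$,
$$
\sum_{|I|\le K}\|Z^IU(\tau,0)f_\nu\|_2\lesssim\sum_{|I|\le K}\|Z^If_\nu\|_2\lesssim\varphi^{d/2}.
$$
The last step uses $\varphi^2\tau\ge1$. Sobolev's inequality at scale $1/\varphi$ now gives
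$$
|U(\tau,0)f_\nu(x)|\lesssim\varphi^d\big(1+|x-x_\nu(\tau)|/\varphi\tau\big)^{-2d}.
$$

It remains to show that the points $x_\nu(\tau)$ are separated by $\gtrsim\varphi\tau$, for then the sum over $\nu$ is $O(\varphi^d)$. If $\epsilon_1$ is small, the trajectories stay in $|\xi|<1/2$. Let $(X,\Xi)$ be the difference of two of them. Then $X(0)=0$, $|\Xi(0)|\ge\varphi\ge\theta$, and
$$
\dot X=H(t)\Xi+O(|X|/\ell),\qquad|\dot\Xi|\lesssim|X|/\ell^2+(|\Xi|+\theta)/\ell,
$$
where $H$ is bounded and $H\le-cI$. So $|X|/\ell+|\Xi-\Xi(0)|\lesssim\epsilon_1|\Xi(0)|$. For small $\epsilon_1$ this gives $-\dot X\cdot\Xi(0)\gtrsim|\Xi(0)|^2$, and therefore $|X(\tau)|\gtrsim\varphi\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{restr}]
Let $q=p'$ and $1\le\mu\le\la$. Put
$$N=\la/\mu,\qquad\Lambda=N^{\bar s},\qquad\theta_0=N^{-s/(2+s)}=\Lambda^{-1/(2+\kappa)}.$$
Dilate all lengths by $\la$, so that the spectral interval becomes $[1,1+1/N)$. By duality we must show, for $u$ in the range of the corresponding projection, that
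\begin{equation}\label{goal}
\|u\|_q\lesssim Q\|u\|_2,\qquad Q=N^{\delta_s(p)-n\vt}=\max\{\Lambda^{-1/2},(\theta_0^d/\Lambda)^\vt\}.
\end{equation}
By \eqref{heat} we may assume that $N$ is large. It suffices to split every such $u$ into a function which is $O(Q\|u\|_2)$ in $L^q$ and one which is $O(\Lambda^{-1}\|u\|_2)$ in $L^2$. Indeed, we can split $e^Lu$ in this way and then apply $e^{-L}$, which in the new units is uniformly bounded from $L^q$ and from $L^2$ to $L^q$.

\emph{Step 1: localisation.} Take a partition of unity adapted to boundedly overlapping coordinate balls $B$ of radius $\epsilon_0\Lambda$, with $\epsilon_0$ small and fixed. Call the pieces $u_B$, and put
$$m_B=\|u\|_{H^1(B)}+\Lambda\|(L-1)u\|_{L^2(B)}.$$
Then $\sum m_B^2\lesssim\|u\|_2^2$. So it is enough to split each $u_B$ on $B$, with $m_B$ in place of $\|u\|_2$.

In coordinates $\varrho(L-1)=-\operatorname{div}A\nabla-\varrho$. After a linear change of variables and a modification outside $B$, we may assume that $c=(A,\varrho)$ is uniformly close to $(I,1)$ on $\RR^n$ and that $c(N\,\cdot)$ is bounded in $C^s(\RR^n)$. Let $c_\theta$ be the smooth truncation of $c$ to frequencies at most $\theta$. Then $|c-c_\theta|\lesssim(N\theta)^{-s}$, and all derivatives of $c_1$ of positive order are $O(\Lambda^{-1})$. The operator $P=-\operatorname{div}A_1\nabla-\varrho_1$ therefore satisfies $\|Pu_B\|_{H^{-1}}\lesssim\Lambda^{-1}m_B$.

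Let $\Gamma\in C_c^\infty(\RR^n)$ be supported near the unit sphere and equal to $1$ in a smaller neighbourhood of it. The commutator $[P,\Gamma(D)]$ is $O(\Lambda^{-1})$ from $H^1$ to $H^{-1}$. Moreover $P$ is a small perturbation of $-\Delta-1$, which is elliptic on the support of $1-\Gamma$. Hence $\|(1-\Gamma(D))u_B\|_{H^1}\lesssim\Lambda^{-1}m_B$. This is the $L^2$ part of the splitting.

Write $\Gamma$ as a finite sum of functions $\Gamma_i$ with small supports, and let $v=\Gamma_i(D)u_B$. Choose coordinates $(t,x)$ centred in $B$, with dual variables $(\xi_0,\xi)$, so that $\Gamma_i$ is supported near $(-1,0)$. There the symbol of $P$ is an elliptic multiple of $\xi_0+\mathfrak a(c_1,\xi)$, modulo $O(\Lambda^{-1})$. Here $\mathfrak a$ is smooth and, for $|\xi|\le1/2$, is close in $C^2$ to $\sqrt{1-|\xi|^2}$. We cut it off for larger $\xi$. All space derivatives of these symbols are $O(\Lambda^{-1})$, so the operators compose as their symbols do, up to errors $O(\Lambda^{-1})$ on $L^2$. Writing $a_\theta=\mathfrak a(c_\theta,\xi)$, we obtain
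$$
\|(D_t+a_1^w)v\|_{L^2(\RR^n)}\lesssim\Lambda^{-1}m_B,\qquad\|v\|_{L^2(\RR^n)}\lesssim m_B.
$$
Normalise by $m_B=\Lambda^{1/2}$. The energy identity gives $\sup_t\|v(t)\|_2\lesssim1$. Also $v=\chi(D_x)v$ for a real $\chi$ as in Lemma \ref{disp}, so $\|v\|_\infty\lesssim1$.

\emph{Step 2: slabs.} For $\theta_0\le\theta\le1$ put $\ell=\Lambda\theta^\kappa$. We claim that $a_\theta$ satisfies \eqref{struct}. If $s\le1$, then $|\nabla c_\theta|\lesssim N^{-s}\theta^{1-s}=\theta/\ell$, and we take $a'=0$. If $s>1$, put $W=\theta\ell=N\theta^{2/s}\ge1/\theta$. Then
\begin{gather*}
|\nabla c_{1/W}|\lesssim N^{-1}\le\ell^{-1},\qquad|\nabla^2c_{1/W}|\lesssim N^{-s}W^{s-2}=\ell^{-2},\\
|\nabla(c_\theta-c_{1/W})|\lesssim N^{-s}W^{s-1}=\theta/\ell,
\end{gather*}
and we take $a'=\partial_c\mathfrak a(c_\theta,\xi)\nabla_xc_{1/W}$. In both cases Bernstein's inequality controls the higher derivatives, and the claim follows.

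Next, $(N\theta)^{-s}\le1/\ell$. This is an equality for $s\le1$, and is equivalent to $\theta\ge\theta_0$ for $s>1$. So $a_1-a_\theta\in\ell^{-1}\cS_1$. On every interval $I$ of length $\epsilon_1\ell$ we conclude that
\begin{equation}\label{force}
\|(D_t+a_\theta^w)v\|_{L^1(I;L^2)}\lesssim1.
\end{equation}

\emph{Step 3: level sets.} Let $U$ be the propagator of $D_t+a_\theta^w$, let $t_0\in I$, and let $G$ be supported in $I\times\RR^d$. Then
$$
\Big\|\int U(t_0,t)\chi(D)G(t)\,dt\Big\|_2^2\lesssim\|G\|_{q_*'}^2+\theta^d\|G\|_1^2.
$$
To see this, expand the square and use Lemma \ref{disp}. Where $|t-t'|>\theta^{-2}$, the kernel is $O(\theta^d)$. Where $|t-t'|\le\theta^{-2}$, interpolation with unitarity gives the $L^{q_*'}\to L^{q_*}$ bound $|t-t'|^{-2/q_*}$, and the Hardy-Littlewood-Sobolev inequality applies.

By Duhamel's formula and \eqref{force}, every set $\Omega\subset I\times\RR^d$ of finite measure therefore satisfies
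$$
\int_\Omega|v|\lesssim|\Omega|^{1/q_*'}+\theta^{d/2}|\Omega|.
$$
Let $\Omega$ be the part of the slab where $|v|>\alpha=C_0\theta^{d/2}$. If $C_0$ is large, the last term is absorbed, and $|\Omega|\lesssim\alpha^{-q_*}$. The ball $B$ meets $O(\theta^{-\kappa})$ slabs, and $q_*+2\kappa/d=q_s$. With $\alpha_0=C_0\theta_0^{d/2}$ we thus have
$$
|B\cap\{|v|>\alpha\}|\lesssim\alpha^{-q_s},\qquad\alpha_0\le\alpha\le C_0.
$$
For $\alpha>C_0$ this set is empty. For $\alpha<\alpha_0$ we use Chebyshev's bound $\Lambda\alpha^{-2}$, and we note that $\Lambda\alpha_0^{-2}\approx\alpha_0^{-q_s}$. Integration in $\alpha$ gives $\|v\|_{L^q(B)}\lesssim1$ for $q>q_s$, and $\|v\|_{L^q(B)}\lesssim\Lambda^{1/q}\theta_0^{d\vt}$ for $2<q<q_s$. In both cases $\|v\|_{L^q(B)}\lesssim Qm_B$. This proves \eqref{goal}.
\end{proof}

\section{Restriction estimates - trapping metrics}

\begin{proposition}\label{polyprop}
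Let $g$ be as in Theorem C and assume \eqref{poly}. Then for $1\le p<2$ the condition $(R_{p,\gamma})$ holds with $\gamma=n\vt-\min\{1,(n+1)\vt\}/(2+2a)$.
\end{proposition}

\begin{proof}
By \eqref{heat} and interpolation it suffices to take $q=p'=q_*$. Then $n\vt-1/2=1/q$, and we must show that
\begin{equation}\label{goal2}
\|E[\la,\la+\mu)\|_{2\to q}\lesssim\la^{n\vt}(\mu/\la)^{1/(2+2a)},\qquad0<\mu\le\la.
\end{equation}
For $\la\le1$ this follows from the low energy estimate $\|dE(\la)\|_{p\to q}\lesssim\la^{2n\vt-1}$ of \cite[Theorem 1.2]{GHS}, which holds on bounded intervals without any assumption on trapping.

Let $\la\ge1$. Sogge's estimate \cite{So2} and a partition of unity give
\begin{equation}\label{sogge}
\|v\|_q\lesssim\la^{1/q}\big(\|v\|_2+\la^{-1}\|(L-\la^2)v\|_2\big).
\end{equation}
Summing over unit intervals proves \eqref{goal2} for $\mu\ge1$.

Now let $\mu\le1$, and let $u$ be a unit vector in the range of $E[\la,\la+\mu)$. Put $m=(\la^a\mu)^{1/2}$. Stone's formula and \eqref{poly} give $\|u\|_{L^2(B_4)}\lesssim m$. Since $\|(L-\la^2)u\|_2\lesssim\la\mu$, we also have $\|\nabla u\|_{L^2(B_3)}\lesssim\la m$. Take $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. By \eqref{sogge}, $\|\chi u\|_q\lesssim\la^{1/q}m$. Moreover
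$$
(-\Delta-\la^2-i\la\mu)(1-\chi)u=f_1+f_2,
$$
where $\|f_1\|_2\lesssim\la\mu$, and $f_2$ is supported in $B_3$ with $\|f_2\|_2\lesssim\la m$. The free resolvent at $\la^2+i\la\mu$ maps $L^2$ to $L^q$ with norm $O(\la^{1/q-1}\mu^{-1/2})$, by the Stein-Tomas theorem. It maps $L^2(B_3)$ to $L^q$ with norm $O(\la^{1/q-1})$, by \cite{RV}. Hence $\|(1-\chi)u\|_q\lesssim\la^{1/q}m$. Applying \eqref{sogge} also to $u$ itself, we get
$$
\|u\|_q^2\lesssim\la^{2n\vt}\min\{\la^{-1},\la^a(\mu/\la)\}\le\la^{2n\vt}(\mu/\la)^{1/(1+a)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem C]
In case (i), combine Theorem \ref{trap} with Proposition \ref{mult} for $\gamma=n\vt$. In case (ii), combine Propositions \ref{polyprop} and \ref{mult}. The two conclusions are incompatible, so the cases exclude each other.

If (i) fails, then for some $N$ there are no resonances with $\Re\zeta\ge N$ and $\Im\zeta\ge-(\Re\zeta)^{-N}$. Such a resonance-free region implies a polynomial bound for the cut-off resolvent on the real axis. This is the standard consequence of the exponential resolvent bound and the semiclassical maximum principle of Tang and Zworski \cite[Lemmas 1 and 2]{TZ}. So (ii) holds.
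\end{proof}

\part{Applications}

\section{Stable and hyperbolic trapping}

\noindent{\bf 8.1. Stable trapping.} Let $g=dr^2+f(r)^2d\omega^2$ on $\RR^n$, $n\ge3$. Suppose that $f$ is smooth and positive, equals $r$ for small and for large $r$, and has a non-degenerate local maximum. Separation of variables leads to a one-dimensional semiclassical operator whose potential $f^{-2}$ has a well. So $L$ has quasimodes supported in a fixed compact set, with errors $O(\la^{-N})$ for every $N$. By the main theorem of \cite{TZ}, such quasimodes produce resonances as in Theorem C (i). Hence
$$\delta_L(p)=n\Big|\frac1p-\frac12\Big|,\qquad1\le p\le\infty.$$
In particular no $\beta<(n+1)/2$ makes \eqref{Hor} sufficient on all $L^p$, $1<p<\infty$. Thus the index obtained in \cite{DOS,COSY} from Gaussian bounds alone is attained by a smooth compactly supported perturbation of the Euclidean Laplacian.

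\medskip
\noindent{\bf 8.2. Hyperbolic trapping.} Suppose instead that the trapped set is hyperbolic and satisfies the pressure condition of Nonnenmacher and Zworski \cite{NZ}. They prove that the cut-off resolvent is $O(\la^{-1}\log\la)$ for large $\la$. So \eqref{poly} holds for every $a>0$, and Theorem C gives
$$\delta_L(p)=n\Big|\frac1p-\frac12\Big|-\frac12\qquad\text{for }\Big|\frac1p-\frac12\Big|\ge\frac1{n+1}.$$
The lower bound here is Case (1) of Section 3.3, with $b=0$ and $\rho=1$, in a ball where $g$ is Euclidean. In the Stein-Tomas range this kind of trapping therefore leaves the Euclidean index unchanged.

\end{document}
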